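\documentclass[11pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks,citecolor=cyan,linkcolor=blue]{hyperref}

\newcommand{\ep}{\epsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\mass}{mass}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\renewcommand{\thecorA}{\Alph{thmA}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{defi*}{Definition}

\numberwithin{equation}{section}

\title[Rigidity of high-degree Gromov-Thurston manifolds]{Mostow rigidity and commensurability of high-degree Gromov-Thurston manifolds}
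\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Mostow rigidity for Gromov-Thurston manifolds of dimension at least 4 and of a common high branching degree, and for all their finite covers. We compute the abstract commensurators of their fundamental groups, and deduce that branched covers of one pair with different high degrees are never commensurable. The main step is a Kazhdan-Margulis type bound for Dehn fillings, obtained from straight simplices and approximate groups.
\end{abstract}

\maketitle

\section{Introduction}

Gromov and Thurston \cite{GT} showed that branched coverings turn hyperbolic manifolds of dimension at least 4 into negatively curved manifolds which, in general, are not locally symmetric. We work with the following version of their construction.

\begin{defi*}[Branching Pair and GT-Manifold]
A {\em branching pair} $(M,B)$ of dimension $d$ consists of a closed connected orientable hyperbolic $d$-manifold $M$ and a non-empty closed embedded totally geodesic submanifold $B$ of codimension 2. A {\em GT-manifold of degree $k$} over $(M,B)$ is a closed connected manifold $V$ with a covering $V\to M$ branched over $B$, whose local degree is $k$ at every point above $B$. We equip $V$ with the pulled-back metric, which is hyperbolic with cone angle $2\pi k$ along the preimage of $B$.
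\end{defi*}

In the standard examples $B$ is connected and bounds a compact orientable totally geodesic hypersurface $W$. Following Sisto and Viaggi \cite{SV}, we then call $(M,B)$ a {\em GT-pair} and write $M_k$ for the $k$-fold cyclic branched cover dual to $W$. All finite covers of $M_k$ are GT-manifolds of degree $k$. We say that two GT-manifolds are {\em commensurable} if they have homotopy equivalent finite covers.

Sisto and Viaggi raise the problem of classifying these manifolds up to homotopy equivalence, commensurability, and quasi-isometry, and they single out the missing analogue of Mostow rigidity as a central difficulty. They find a constant $I$, depending on the GT-pair, such that $M_k$ and $M_{k'}$ have different homotopy types if $\max\{k,k'\}>I\gcd(k,k')$, and such that $|\Out(\pi_1(M_k))|$ divides $I^kk$. This criterion does not separate $M_{2k}$ from $M_{3k}$, and it gives no information on finite covers.

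In this article we prove Mostow rigidity in high degree, for all finite covers at once, and apply it to the commensurability problem. For a single GT-pair the outcome is the following.

\begin{restatable}{corA}{cyclic}
\label{corA:cyclic}
Let $(M,B)$ be a {\rm GT}-pair of dimension $d\ge4$. There are integers $k_0,e>0$ such that the following holds for all $k\ge k_0$.
\begin{enumerate}
\item $M_k$ is not commensurable with $M_{k'}$ for any $k'\neq k$.
\item $\Out(\pi_1(M_k))=\Isom(M_k)$, and this group has order exactly $ek$.
\end{enumerate}
\end{restatable}

Here is the rigidity theorem. It makes no assumption on the collar of the branch locus, and its threshold is independent of the number of sheets of the coverings.

\begin{restatable}{thmA}{mostow}
\label{thmA:mostow}
Let $(M,B)$, $(M',B')$ be branching pairs of dimension $d\ge4$. There exists $k_0$ with the following property. If $V,V'$ are {\rm GT}-manifolds of degree $k\ge k_0$ over $(M,B)$ and $(M',B')$, then every homotopy equivalence $V\to V'$ is homotopic to a unique isometry.
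\end{restatable}

To compare different degrees we need a numerical invariant of the pair. Write $M=\mb{H}^d/\Pi$, and let $\mc{B}$ be the set of components of the preimage of $B$ in $\mb{H}^d$. The group $\hat\Pi$ of isometries of $\mb{H}^d$ preserving $\mc{B}$ contains $\Pi$ with finite index (Lemma \ref{lem:isom}).

\begin{defi*}[Rotation Order and Commensurable Pairs]
The {\em rotation order} $\nu(M,B)\ge1$ is the largest order of a rotation in $\hat\Pi$ about a member of $\mc{B}$. Two branching pairs are {\em commensurable} if they have a common finite Riemannian cover in which the two branch loci have the same preimage.
\end{defi*}

\begin{restatable}{thmA}{classify}
\label{thmA:classify}
Let $(M,B)$, $(M',B')$ be branching pairs of dimension $d\ge4$. There exists $k_0$ such that the following holds for all {\rm GT}-manifolds $V,V'$ of degrees $k,k'\ge k_0$ over $(M,B)$ and $(M',B')$.
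\begin{enumerate}
\item If $V$ and $V'$ are commensurable, then $k\,\nu(M,B)=k'\,\nu(M',B')$.
\item If $k=k'$, then $V$ and $V'$ are commensurable if and only if $(M,B)$ and $(M',B')$ are.
\end{enumerate}
\end{restatable}

For pairs of equal rotation order this is a complete classification in high degree. We do not know whether commensurability with $k\ne k'$ occurs for other pairs. That question is tied to the conjecture that non-trivial branched covers are never hyperbolic, for which see Hamenst\"adt \cite{Ham}. Indeed, if $M_j$ with its branch locus were diffeomorphic to a branching pair $(M',B')$, then $M_{jk}$ would be a GT-manifold of degree $k$ over $(M',B')$.

Theorems \ref{thmA:mostow} and \ref{thmA:classify} come from the computation of an abstract commensurator. Let $O_k$ be the orbifold with underlying space $M$ and isotropy $\mb{Z}/k\mb{Z}$ along $B$. Let $Q_k$ be its fundamental group and $X_k$ its universal cover, with the cone metric pulled back from $M$. The GT-manifolds of degree $k$ are the quotients of $X_k$ by the torsion-free finite-index subgroups of $Q_k$.

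\begin{restatable}{thmA}{comm}
\label{thmA:comm}
Let $(M,B)$ be a branching pair of dimension $d\ge4$. For all sufficiently large $k$, the abstract commensurator of $Q_k$ is $\Isom(X_k)$. It contains $Q_k$ with index $[\hat\Pi:\Pi]$.
\end{restatable}

Most of the new work goes into the following special case.

\begin{restatable}{thmA}{finite}
\label{thmA:finite}
Let $(M,B)$ be a branching pair of dimension $d\ge4$, and let $k$ be sufficiently large. Let $\Lambda$ be a group that contains $Q_k$ with finite index and has no non-trivial finite normal subgroup. Then the inclusion of $Q_k$ in $\Isom(X_k)$ extends to an embedding of $\Lambda$.
\end{restatable}

Our thresholds come from a limiting argument and are not effective. We leave open the case of small degrees and the classification up to quasi-isometry.

\subsection*{Commensurators and the Hilbert-Smith conjecture}
Two further facts lead from Theorem \ref{thmA:finite} to Theorem \ref{thmA:comm}.

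The first is that the commensurator of $Q_k$ has locally compact closure in the homeomorphism group of the boundary sphere. We do not claim this as new. For geometrically rigid hyperbolic groups it follows from Conjecture 1.1 of Lazarovich, Krishna M S, and Mj \cite{LKM}, who study the average distortion of commensurations and report in their Section 8.5 that the conjecture has been resolved. See also Lazarovich \cite{Laz} for earlier uniform estimates on finite-index subgroups. We include a proof for our groups.

The second is the Hilbert-Smith conjecture for $S^{d-1}$, which we use in the way familiar from Furman \cite{Fur} and Mj \cite{Mj}. For $d=4$ it is a theorem of Pardon \cite{Par}. For $d\ge5$ we rely on the recent preprint \cite{OAI}. It is invoked once, in the last step of the proof of Theorem \ref{thmA:comm}. The following results do not depend on it in any dimension: Theorem \ref{thmA:finite}, Corollary \ref{corA:cyclic}(2), and the conclusions of Theorems \ref{thmA:mostow} and \ref{thmA:classify} for homotopy equivalent $V,V'$ that are regular branched covers, such as $M_k$ and $M'_{k'}$.

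These two facts can only show that $Q_k$ has finite index in its commensurator. They do not bound the index or locate the branch locus. That is the role of Theorem \ref{thmA:finite}.

\subsection*{Overview and outline}
As in \cite{SV}, we regard $Q_k$ as a Dehn filling of $\pi_1(M-B)$. In Section \ref{sec:geometry} we realise the fillings by negatively curved metrics that converge to a cusped metric on $M-B$.

In Section \ref{sec:straight} we represent each commensuration by a map which is straight on simplices. Straight simplices of dimensions $d$ and $d-1$ have bounded volume. This produces a function $\theta$ on the commensurator with bounds that depend neither on the commensuration nor on $k$.

In Section \ref{sec:index} we bound the index of $Q_k$ in its finite extensions. For lattices in a Lie group such a bound comes from the Kazhdan-Margulis theorem. Here there is no ambient Lie group, and we show instead that the third convolution power of $\theta$ is large near the identity. If the index were unbounded, the Balog-Szemer\'edi-Gowers theorem and the structure theorem of Breuillard, Green, and Tao \cite{BGT} would give a large finite subgroup that is almost normal. We rule this out using the action on the boundary sphere. The idea of replacing Lie theory by approximate groups is that of the generalised Margulis lemma in \cite{BGT}.

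Once $k$ exceeds the index, a finite extension has to preserve the branch locus. In Section \ref{sec:isometric} we combine this with Smith theory and Mostow rigidity of $M$ to prove Theorem \ref{thmA:finite}. Section \ref{sec:comm} contains the proof of Theorem \ref{thmA:comm}, and Section \ref{sec:proofs} the proofs of the remaining statements.

\section{Geometry of the branched cover}
\label{sec:geometry}

We fix a branching pair $(M,B)$ of dimension $d\ge4$. By ``large $k$'' we mean larger than a constant depending only on $(M,B)$.

Set $G=\pi_1(M-B)$. The group $Q_k$ is the quotient of $G$ by the $k$-th powers of all meridians, and we use the same letter for an element of $G$ and for its image in $Q_k$. The kernel $N_k$ of $Q_k\to\Pi$ is generated by the meridians. It is the deck group of the branched covering $p_k:X_k\to\mb{H}^d$.

\subsection{Negatively curved fillings}
The following warped product construction is standard, compare \cite{GT,Fuj,Bel}.

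\begin{lem}
\label{lem:metrics}
There are a complete Riemannian metric on $M-B$ and, for large $k$, Riemannian orbifold metrics on $O_k$, all with curvature at most $-1$, such that:
\begin{enumerate}
\item Each end of $M-B$ is a cusp, with metric $dr^2+e^{cr}g_0$ for $r\le0$ and some $c>0$.
\item Every compact subset of $M-B$ embeds in $O_k$ for all sufficiently large $k$, by a map that preserves the Riemannian metric and is isotopic to the inclusion in $M-B$.
\end{enumerate}
\end{lem}

\begin{proof}
On an embedded tube of radius $2r_0$ about $B$, the hyperbolic metric is locally
\[
dr^2+f_1(r)^2d\vartheta^2+f_2(r)^2g_B,
\]
with $f_1=\sinh$ and $f_2=\cosh$. For any positive $f_1,f_2$ this formula defines a metric on the product of an interval with the unit normal bundle of $B$. Its sectional curvatures are convex combinations of
\[
-\frac{f_1''}{f_1},\qquad-\frac{f_2''}{f_2},\qquad-\frac{f_1'f_2'}{f_1f_2},\qquad-\frac{1+(f_2')^2}{f_2^2}.
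\]
Continue $f_1,f_2$ from $[r_0,2r_0)$ to $(-\infty,2r_0)$ so that they and their first two derivatives are positive, and so that both equal $e^r$ near $-\infty$. This gives a complete metric on $M-B$ with a negative upper curvature bound.

Put $r_k=-\log(2k)$. On $[r_k,r_k/2]$ replace $f_1,f_2$ by
\[
e^r-\frac{e^{-r}}{4k^2}=\frac{\sinh(r-r_k)}{k},\qquad e^r+\frac{e^{-r}}{4k^2}=\frac{\cosh(r-r_k)}{k},
\]
and cut off the correction terms on $[r_k/2,r_k/2+1]$, where their relative size is $O(1/k)$. The result closes up at $r=r_k$ to an orbifold metric on $O_k$. For large $k$ its curvature is at most $-1/2$ on the modified region. Finally, rescale all the metrics by one common factor.
\end{proof}

Let $Y_\infty$ and $Y_k$ be the universal covers of $M-B$ and $O_k$ with these metrics. They are Hadamard manifolds, see \cite[Chapter III.$\mc{G}$]{BH} for the orbifold case. Thus $Y_k$ is $X_k$ with a different $Q_k$-invariant metric, and $Q_k$ is a hyperbolic group with boundary $Z_k:=\partial Y_k\cong S^{d-1}$.

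Choose basepoints $o$ in all these spaces above one point of $M-B$, and identify $Y_k$ and $Y_\infty$ with the tangent space at that point by the exponential map. Lemma \ref{lem:metrics}(2) has the following consequence.
\begin{itemize}
\item[$(*)$] Fix $R>0$ and $g\in G$. For all sufficiently large $k$, the metrics of $Y_k$ and $Y_\infty$, the orbits $Q_ko$ and $Go$, and the two actions of $g$ agree on the ball of radius $R$ about $o$.
\end{itemize}
We also record that, by comparison with $\mb{H}^2$, angles are controlled by Gromov products:
\begin{equation}
\label{eq:angle}
\angle_o(y,y')\le\pi e^{-(y|y')_o}.
\end{equation}

\subsection{Axes and symmetries}

\begin{dfn}[Axis]
An {\em axis} is a component $A$ of the preimage of $B$ in $X_k$. We write $\bar A=p_k(A)\in\mc{B}$, and we denote by $\rho_A\in N_k$ a meridian fixing $A$.
\end{dfn}

The element $\rho_A$ has order $k$. Fixed sets of isometries of $Y_k$ are convex, so every non-trivial power of $\rho_A$ has fixed set $A$ in $Y_k$ and fixed set $\partial A\cong S^{d-3}$ in $Z_k$. In particular $A$ is totally geodesic in $Y_k$ and is determined by $\partial A$. Every finite subgroup of $Q_k$ fixes a point of $Y_k$, hence lies in some $\langle\rho_A\rangle$. The covering $A\to\bar A$ is an isometry for the cone metric, so $\Stab_{N_k}(A)=\langle\rho_A\rangle$. The map $A\mapsto\bar A$ identifies the set of $N_k$-orbits of axes with $\mc{B}$, and $\Stab_{Q_k}(A)$ acts cocompactly on $A$.

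Write $\hat Q_k=\Isom(X_k)$.

\begin{lem}
\label{lem:isom}
The index $[\hat\Pi:\Pi]$ is finite. For large $k$ there is an exact sequence
\[
1\to N_k\to\hat Q_k\to\hat\Pi\to1,
\]
and $\hat Q_k$ acts faithfully on $Z_k$.
\end{lem}

\begin{proof}
The group $\hat\Pi$ is closed and contains the Zariski dense group $\Pi$, so its Lie algebra is an ideal in $\mathfrak{so}(d,1)$. Since $\hat\Pi$ is not transitive on $\mb{H}^d$, it is discrete.

An isometry of $X_k$ preserves the union of the axes. The complement of this union is connected and $p_k$ is a local isometry on it, so the isometry covers an element of $\hat\Pi$. Conversely, $X_k$ is the universal cover of the orbifold $\mb{H}^d$ with isotropy $\mb{Z}/k\mb{Z}$ along $\mc{B}$, so every element of $\hat\Pi$ lifts.

The kernel of the action on $Z_k$ is a finite normal subgroup. Its image in the lattice $\hat\Pi$ is trivial, so it lies in some $\langle\rho_A\rangle$. As no axis is invariant under $Q_k$, it is trivial.
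\end{proof}

\begin{lem}
\label{lem:normaliser}
Let $\Gamma<\Homeo(Z_k)$ be such that $\Gamma\cap Q_k$ has finite index in both $\Gamma$ and $Q_k$.
\begin{enumerate}
\item The centraliser of $\Gamma$ in $\Homeo(Z_k)$ is trivial, and $\Gamma$ normalises no non-trivial finite subgroup of $\Homeo(Z_k)$.
\item $\Gamma$ has finite index in its normaliser in $\Homeo(Z_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
A homeomorphism commuting with $\Gamma$ fixes the attracting points of its loxodromic elements, and these are dense. A finite group normalised by $\Gamma$ is centralised by a finite-index subgroup. This proves (1). The hyperbolic group $\Gamma$ has boundary $S^{d-1}$, so it does not split over a virtually cyclic subgroup \cite{Bow}. Hence $\Out(\Gamma)$ is finite \cite{BF}, and (2) follows from (1).
\end{proof}

Let $\mc{C}_k$ be the commensurator of $Q_k$ in $\Homeo(Z_k)$. Any isomorphism between finite-index subgroups of $Q_k$ is conjugation by its boundary map. By Lemma \ref{lem:normaliser}(1), $\mc{C}_k$ is therefore the abstract commensurator of $Q_k$. It contains $\hat Q_k$.

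\begin{dfn}[Finite Extension]
A {\em finite extension} of $Q_k$ is a subgroup of $\Homeo(Z_k)$ containing $Q_k$ with finite index.
\end{dfn}

These are the groups in Theorem \ref{thmA:finite}, since a non-elementary hyperbolic group acts on its boundary with finite kernel. They are all contained in $\mc{C}_k$.

\subsection{No escape of mass}
We view elements of a group ring as finitely supported functions on the group, and multiply them by convolution. From now on $\lim$ denotes the limit along a fixed non-principal ultrafilter on $\mb{N}$.

\begin{lem}
\label{lem:escape}
Let $S$ be a finite generating set of $G$, and let $k(n)\to\infty$. For $a,s\in S$, let $T_n$ and $T_n^{a,s}$ be elements of $\mb{R}Q_{k(n)}$ with uniformly bounded $\ell^1$-norms. Suppose that the coefficients of $T_n$ sum to $1$ and that
\[
(a-1)T_n=\sum_{s\in S}T_n^{a,s}(s-1)\qquad\text{for all }a\in S.
\]
Then $T(g):=\lim T_n(g)$ defines an element of $\ell^1(G)$ whose coefficients sum to $1$.
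\end{lem}

\begin{proof}
Our identifications extend radially to the visual compactifications, so all the spaces $Y_k\cup Z_k$ become one closed ball $\bar Y=Y_\infty\cup\partial Y_\infty$. Let $a_n$ be the homeomorphism of $\bar Y$ given by the action of $a\in S$ on $Y_{k(n)}$. Then $a_n$ converges uniformly to the action of $a$ on $Y_\infty\cup\partial Y_\infty$. On the ball of radius $R$ this is $(*)$. If $y$ is outside that ball and $y_R\in[o,y]$ is at distance $R$ from $o$, then $(ay|ay_R)_o\ge R-d(o,ao)$ in each of the spaces, and we use \eqref{eq:angle}.

Let $\mu$ be the weak-$*$ limit of the signed measures $\mu_n=\sum_qT_n(q)\delta_{qo}$ on $\bar Y$. It has total mass 1, and by $(*)$ its restriction to $Y_\infty$ is $\sum_{g}T(g)\delta_{go}$. For a continuous function $\psi$ on $\bar Y$ we have
\[
\int\psi\circ a_n\,d\mu_n-\int\psi\,d\mu_n=\sum_{s\in S}\sum_{q}T_n^{a,s}(q)\bigl(\psi(qso)-\psi(qo)\bigr).
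\]
By \eqref{eq:angle}, the terms with $d(o,qo)>R$ have a total which tends to zero as $R\to\infty$, uniformly in $n$. Passing to the limit, we find that $a_*\mu-\mu$ is concentrated on the orbit $Go$. Hence the restriction of $\mu$ to $\partial Y_\infty$ is $G$-invariant, and so is its total variation.

Consider a component of the preimage of a cusp in $Y_\infty$. The corresponding meridian is a parabolic isometry fixing the common endpoint of the rays $r\to-\infty$ in that component. Any finite measure on $\partial Y_\infty$ that it preserves is concentrated at this point. There is more than one such component, and rays going into different components are not asymptotic. So $\mu$ vanishes on $\partial Y_\infty$, which proves the lemma.
\end{proof}

\section{Straightening commensurations}
\label{sec:straight}

In this section we construct the function on which all later estimates rest.

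\begin{pro}
\label{pro:theta}
There are a finite symmetric generating set $S$ of $G$ and a constant $C\ge1$ with the following property. For every large $k$ there are functions $\theta$ and $\theta_{a,s}$ $(a,s\in S)$ from $\mc{C}_k$ to $\mb{R}$, finitely supported on each coset $\lambda Q_k$, such that for all $\lambda\in\mc{C}_k$:
\begin{enumerate}
\item $\sum_{q\in Q_k}\theta(\lambda q)=1$.
\item $\sum_{q\in Q_k}|\theta(q\lambda)|\le C$ and $\sum_{q\in Q_k}|\theta_{a,s}(q\lambda)|\le C$.
\item $\theta(a^{-1}\lambda)-\theta(\lambda)=\sum_{s\in S}\bigl(\theta_{a,s}(\lambda s^{-1})-\theta_{a,s}(\lambda)\bigr)$ for all $a\in S$.
\end{enumerate}
\end{pro}

Recall that the {\em straight simplex} on an ordered tuple of points in a Hadamard manifold is defined by iterated geodesic coning. It is a Lipschitz map, compatible with faces and with isometries. If the curvature is at most $-1$ and the simplex has dimension at least 2, then its volume, counted with multiplicity, is at most $\pi$, see \cite{Gro,IY}.

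\begin{proof}
Triangulate $M$ so that $B$ is a full subcomplex, order the vertices, and lift the triangulation to $X_k$. Choose once and for all a lift of each open $d$-simplex to the universal cover of $M-B$. Let $F$ be the sum of the corresponding positively oriented simplices of $X_k$. The $Q_k$-translates of $F$ sum to the fundamental cycle of $X_k$, and
\[
\partial F=\sum_j(s_j\tau_j-\tau_j).
\]
Here the $\tau_j$ are oriented lifts of the $(d-1)$-simplices of $M$, and the elements $s_j\in G$ do not depend on $k$. Let $S$ be a finite symmetric generating set containing them.

Let $Q_k\times Q_k$ act on pairs consisting of an element $\lambda\in\mc{C}_k$ and a vertex $x$ of $X_k$ by $(q,q')(\lambda,x)=(q\lambda q'^{-1},q'x)$, and let it act on $Y_k$ through the first factor. The stabiliser of a pair is finite, so it fixes a point of $Y_k$. Thus there is an equivariant map $(\lambda,x)\mapsto f_\lambda(x)\in Y_k$. Extending by straight simplices, we obtain maps $f_\lambda:X_k\to Y_k$ with
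\[
f_{q\lambda q'}=q\circ f_\lambda\circ q'\qquad(q,q'\in Q_k).
\]
In particular $f_\lambda\circ q=(\lambda q\lambda^{-1})\circ f_\lambda$ for $q\in Q_k\cap\lambda^{-1}Q_k\lambda$. So $f_\lambda$ is a continuous quasi-isometry with boundary map $\lambda$. It is proper, and its degree is the degree $\varepsilon(\lambda)=\pm1$ of $\lambda$. Note that $\varepsilon=1$ on $Q_k$.

Choose a compactly supported $d$-form $\omega$ on $Y_\infty\cong\mb{R}^d$ with integral 1. For $a\in S$ choose a compactly supported $(d-1)$-form $\eta_a$ with $d\eta_a=(a^{-1})^*\omega-\omega$. By $(*)$, for large $k$ we may regard these as forms on $Y_k$ satisfying the same identities. Also by $(*)$, the functions $\sum_q|q^*\omega|$ and $\sum_q|q^*\eta_a|$ on $Y_k$ are bounded independently of $k$. Define
\[
\theta(\lambda)=\varepsilon(\lambda)\int_Ff_\lambda^*\omega,\qquad
\theta_{a,s}(\lambda)=\varepsilon(\lambda)\sum_{j:\,s_j=s^{-1}}\int_{\tau_j}f_\lambda^*\eta_a.
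\]
These are finitely supported on $\lambda Q_k$ because $f_\lambda$ is proper. The sum in (1) is $\varepsilon(\lambda)\int_{X_k}f_\lambda^*\omega=1$. The sums in (2) are bounded by a constant times the total volume of the straight simplices in $f_\lambda(F)$ and of the $f_\lambda(\tau_j)$. These have dimension at least $d-1\ge2$, and (2) follows. Finally, Stokes' theorem gives
\[
\theta(a^{-1}\lambda)-\theta(\lambda)=\varepsilon(\lambda)\int_{\partial F}f_\lambda^*\eta_a=\varepsilon(\lambda)\sum_j\left(\int_{\tau_j}f_{\lambda s_j}^*\eta_a-\int_{\tau_j}f_\lambda^*\eta_a\right),
\]
which is (3).
\end{proof}

\section{Finite extensions have bounded index}
\label{sec:index}

The aim of this section is the following uniform bound.

\begin{thm}
\label{thm:index}
There exists $I$ such that, for all large $k$, every finite extension $\Lambda$ of $Q_k$ satisfies $[\Lambda:Q_k]\le I$.
\end{thm}

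We use three external results. A {\em $K$-approximate subgroup} of a group is a finite symmetric set $H$ containing the identity such that $H^2$ is covered by $K$ left translates of $H$. For finite sets $E,E'$, the quantity $\|1_E1_{E'}\|_2^2$ is the number of solutions of $e_1e_1'=e_2e_2'$ with $e_i\in E$ and $e_i'\in E'$.

\begin{thm}[Tao {\cite[Section 5]{Tao}}]
\label{thm:bsg}
For every $K$ there exists $K'$ with the following property. Let $E,E'$ be non-empty finite subsets of a group with $\|1_E1_{E'}\|_2^2\ge(|E||E'|)^{3/2}/K$. Then there are a $K'$-approximate subgroup $H$ with $|H|\le K'(|E||E'|)^{1/2}$ and elements $x,y$ such that $|E\cap xH|\ge|E|/K'$ and $|E'\cap Hy|\ge|E'|/K'$.
\end{thm}

\begin{thm}[Breuillard-Green-Tao {\cite[Theorem 1.6]{BGT}}]
\label{thm:bgt}
For every $K$ there exists $K'$ such that any $K$-approximate subgroup of any group is covered by $K'$ left cosets of a finite-by-nilpotent subgroup.
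\end{thm}

\begin{thm}[Mundet i Riera \cite{Mun}]
\label{thm:jordan}
Every finite subgroup of $\Homeo(S^{d-1})$ has an abelian subgroup which is generated by at most $d/2$ elements and whose index is bounded in terms of $d$.
\end{thm}

\subsection{Setup}
Suppose that Theorem \ref{thm:index} fails. Then there are $k(n)\to\infty$ and finite extensions $\Lambda_n$ of $Q_{k(n)}$ of index $m_n\to\infty$. We suppress $n$ and write $Q,\Lambda,m$. Subsets and elements of $\Lambda$, and elements of $\mb{R}\Lambda$, stand for sequences. Constants are independent of $n$, and assertions are meant for almost all $n$ with respect to the ultrafilter.

Restrict the functions of Proposition \ref{pro:theta} to $\Lambda$. They become elements of $\mb{R}\Lambda$, and
\begin{equation}
\label{eq:chain}
(a-1)\theta=\sum_{s\in S}\theta_{a,s}(s-1).
\end{equation}
Call $u\in\mb{R}\Lambda$ {\em admissible} if $\|u\|_\infty\le C$ and $\|u\|_1\le Cm$, and put
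\[
\mass(u)=\lim\|u\|_1/m.
\]
We write $u_U$ for the restriction of $u$ to a set $U$, extended by zero. By Proposition \ref{pro:theta}, the elements $\theta$ and $\theta_{a,s}$ are admissible, and the coefficients of $\theta$ sum to $m$. The same proposition gives, for all $y\in\mb{R}\Lambda$,
\begin{equation}
\label{eq:restrict}
\sum_{q\in Q}(y\theta)(q)=\sum_{\lambda\in\Lambda}y(\lambda),\qquad\sum_{q\in Q}|(\theta y)(q)|\le C\|y\|_1,
\end{equation}
and the inequality also holds with $\theta_{a,s}$ in place of $\theta$.

For $g\in G$ and admissible $v,w$, define a function on $G$ by
\[
\Phi_g(v,w)(x)=\lim m^{-2}(\theta vgw)(x).
\]
Distinct elements of $G$ have distinct images in $Q$ for large $n$. So \eqref{eq:restrict} yields
\begin{equation}
\label{eq:phi}
\|\Phi_g(v,w)\|_{\ell^1(G)}\le C\mass(v)\mass(w).
\end{equation}

\begin{lem}
\label{lem:triangles}
For every $g\in G$, the coefficients of $\Phi_g(\theta,\theta)$ sum to $1$.
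\end{lem}

\begin{proof}
Let $T$ be the restriction of $m^{-2}\theta\theta g\theta$ to $Q$. By \eqref{eq:restrict}, its coefficients sum to 1. The elements $s-1$ generate the augmentation ideal of $\mb{Z}G$ as a left ideal, so we can write $(s-1)g=\sum_{s'\in S}c_{s,s'}(s'-1)$ with fixed $c_{s,s'}\in\mb{Z}G$. Applying \eqref{eq:chain} three times, we get
\[
(a-1)\theta\theta g\theta=\sum_{s_1,s_2,s_3,s\in S}\theta_{a,s_1}\theta_{s_1,s_2}c_{s_2,s_3}\theta_{s_3,s}(s-1).
\]
Restriction to $Q$ commutes with left and right multiplication by elements of $Q$. Hence $(a-1)T=\sum_sT^{a,s}(s-1)$, where $T$ and the $T^{a,s}\in\mb{R}Q$ have bounded $\ell^1$-norms by \eqref{eq:restrict}. Now apply Lemma \ref{lem:escape}.
\end{proof}

\subsection{An almost invariant approximate subgroup}

\begin{dfn}[Large Approximate Subgroup and Block]
A {\em large approximate subgroup} is a $K$-approximate subgroup $H\subset\Lambda$, for some constant $K$, with $0<\lim|H|/m<\infty$. Two of them are {\em equivalent} if each is covered by boundedly many left translates of the other. A {\em block} is a left translate of a large approximate subgroup.
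\end{dfn}

The group $G$ acts on equivalence classes by conjugation. Since $xH=(xHx^{-1})x$, right translates give the same notion of block.

\begin{lem}
\label{lem:blocks}
For every $\delta>0$ there exists $\kappa>0$ with the following property. If $v,w$ are admissible and $\|vw\|_2\ge\delta m^{3/2}$, then there are blocks $U,U'$ with $\mass(v_U)\ge\kappa$ and $\mass(w_{U'})\ge\kappa$.
\end{lem}

\begin{proof}
For $t>0$ let $E=\{|v|\ge t\}$ and $E'=\{|w|\ge t\}$. These sets have at most $Cm/t$ elements. The functions $v-v_E$ and $w-w_{E'}$ have $\ell^2$-norm at most $(tCm)^{1/2}$. By Young's inequality, for a suitable $t=t(\delta)$ we have $\|v_Ew_{E'}\|_2\ge\delta m^{3/2}/2$. Therefore $\|1_E1_{E'}\|_2^2\ge cm^3$ with $c=c(\delta)>0$. The left side is at most $|E||E'|\min\{|E|,|E'|\}$, so $|E|$ and $|E'|$ are both comparable to $m$. The lemma now follows from Theorem \ref{thm:bsg}.
\end{proof}

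\begin{lem}
\label{lem:equivalent}
If $H,H'$ are large approximate subgroups and $\lim m^{-3}\|1_H1_{H'}\|_2^2>0$, then $H$ and $H'$ are equivalent.
\end{lem}

\begin{proof}
Let $E=H^2\cap H'^2$. A solution of $h_1h_1'=h_2h_2'$ is determined by $h_1$, $h_1'$, and $h_2^{-1}h_1\in E$. Hence $\lim|E|/m>0$. Take a maximal family of disjoint sets $x_iE$ with $x_i\in H$. They lie in $H^3$, so there are boundedly many of them. By maximality $H\subset\bigcup x_iEE^{-1}\subset\bigcup x_iH'^4$, and $H'^4$ is covered by boundedly many left translates of $H'$. The same argument applies with $H$ and $H'$ exchanged.
\end{proof}

\begin{pro}
\label{pro:invariant}
There are a large approximate subgroup $H$ and a finite-index subgroup $G_1<G$ such that $gHg^{-1}$ is equivalent to $H$ for all $g\in G_1$.
\end{pro}

\begin{proof}
Let $\beta\le C$ be the supremum of $\mass(\theta_U)$ over all finite unions $U$ of blocks, the empty union included. Choose such unions $U_0\subset U_1\subset\cdots$ with
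\[
\mass(\theta_{U_0})>\beta-\frac1{4C^2}\qquad\text{and}\qquad\mass(\theta_{U_i})\to\beta.
\]
Write $\theta_i=\theta_{U_i}$. The point of the next claim is that one union $U_0$ works for all $g$.

\begin{claim}
For every $g\in G$ we have $\Phi_g(\theta_0,\theta_0)\ne0$.
\end{claim}

\begin{proof}[Proof of the claim]
Since $\|\theta\|_2\le Cm^{1/2}$, the Cauchy-Schwarz inequality gives
\begin{equation}
\label{eq:cs}
|\Phi_g(v,w)(x)|\le C\lim m^{-3/2}\|vgw\|_2.
\end{equation}
On any block, $\theta-\theta_i$ has mass at most $\beta-\mass(\theta_i)$, which tends to zero. By Lemma \ref{lem:blocks} and \eqref{eq:cs}, the functions $\Phi_g(\theta-\theta_i,\theta)$ and $\Phi_g(\theta_i,\theta-\theta_i)$ tend to zero pointwise. So $\Phi_g(\theta_i,\theta_i)\to\Phi_g(\theta,\theta)$ pointwise. On the other hand, \eqref{eq:phi} shows that
\[
\|\Phi_g(\theta_i,\theta_i)-\Phi_g(\theta_0,\theta_0)\|_1\le2C^2\mass(\theta_i-\theta_0)\le\tfrac12.
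\]
By Fatou's lemma $\|\Phi_g(\theta,\theta)-\Phi_g(\theta_0,\theta_0)\|_1\le1/2$, and the claim follows from Lemma \ref{lem:triangles}.
\end{proof}

Write the finitely many blocks of $U_0$ as $x_iH_i=H_i'x_i$. By the claim and \eqref{eq:cs}, for every $g\in G$ there are $i,j$ such that
\[
0<\lim m^{-3}\|1_{x_iH_ig}1_{H_j'x_j}\|_2^2=\lim m^{-3}\|1_{g^{-1}H_ig}1_{H_j'}\|_2^2.
\]
By Lemma \ref{lem:equivalent}, $g^{-1}H_ig$ is equivalent to $H_j'$. For fixed $i,j$, the set of such $g$ is either empty or a coset of the stabiliser of the class of $H_i$. Thus $G$ is a finite union of cosets of these stabilisers. By B. H. Neumann's lemma \cite{Neu}, one of the stabilisers has finite index.
\end{proof}

\subsection{Producing a finite normal subgroup}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $H$ and $G_1$ be as in Proposition \ref{pro:invariant}, and let $S_1$ be a finite symmetric generating set of $G_1$ containing the identity. Say that a subgroup $L<\Lambda$ {\em absorbs} $H$ if boundedly many left cosets of $L$ cover $H$. This property passes to subgroups of bounded index, to the intersection of two subgroups that have it, and to conjugates by any fixed element of $G_1$. So if $L$ absorbs $H$, then for each fixed $j$ so does
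\[
L^{(j)}=\bigcap_{g\in S_1^j}gLg^{-1}.
\]

By Theorem \ref{thm:bgt}, some finite-by-nilpotent subgroup $L$ absorbs $H$. As $\Lambda$ is hyperbolic, $L$ is finite or two-ended. If $L^{(1)}$ were infinite, every $g\in S_1$ would preserve the pair of limit points of $L$. This is impossible, since the image of $G_1$ has finite index in $Q$. Hence $L^{(1)}$ is finite. By Theorem \ref{thm:jordan}, we may replace $L$ by a finite abelian group with at most $d/2$ generators which still absorbs $H$.

Since $|H|\to\infty$, we can now fix an $n$ for which $L^{(d)}$ is non-trivial. Let $\ell$ be a prime dividing its order, and let $E_j=\{x\in L^{(j)}:x^\ell=1\}$. Then $E_0\supset E_1\supset\dots\supset E_d$ are non-zero vector spaces over $\mb{F}_\ell$ of dimension at most $d/2$. So for some $j$ we have
\[
E_j=E_{j+1}=\bigcap_{g\in S_1}gE_jg^{-1}.
\]
Thus the image of $G_1$ normalises the non-trivial finite group $E_j$. This contradicts Lemma \ref{lem:normaliser}(1).
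\end{proof}

\section{Finite extensions act by isometries}
\label{sec:isometric}

Throughout this section $k$ is large, and in particular larger than the constant $I$ of Theorem \ref{thm:index}.

\subsection{Rotation groups}

\begin{lem}
\label{lem:cyclic}
Let $A$ be an axis, and let $R$ be a finite group of orientation-preserving homeomorphisms of $Z_k$ fixing $\partial A$ pointwise. Then $R$ is cyclic, and each of its non-trivial elements has fixed set exactly $\partial A$.
\end{lem}

\begin{proof}
Let $t\in R$ have prime order $\ell$. By Smith theory \cite[Chapters III--V]{Bor}, the fixed set of $t$ is a mod $\ell$ cohomology manifold and cohomology sphere of some dimension $r<d-1$. Moreover $d-1-r$ is even, because $t$ preserves the orientation. The fixed set contains $\partial A\cong S^{d-3}$, so $r=d-3\ge1$. A proper closed subset of a connected cohomology $r$-manifold has vanishing $r$-th cohomology. Hence the fixed set is $\partial A$.

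It follows that $R$ acts freely on $Z_k-\partial A$. The normal exponential map of $A\subset Y_k$ identifies this space with $\mb{R}^{d-2}\times S^1$. So the quotient is an aspherical manifold, and its fundamental group is torsion-free and virtually $\mb{Z}$. That group is therefore infinite cyclic, and $R$ is a quotient of it.
\end{proof}

\begin{lem}
\label{lem:descend}
A finite extension $\Lambda$ of $Q_k$ permutes the boundaries of the axes and normalises $N_k$. There is a homomorphism $\pi:\Lambda\to\hat\Pi$ that agrees with the natural projection on $\Lambda\cap\hat Q_k$ and satisfies $\pi(\lambda)\bar A=\bar A'$ whenever $\lambda\partial A=\partial A'$.
\end{lem}

\begin{proof}
Let $\lambda\in\Lambda$ and let $A$ be an axis. As $[\Lambda:Q_k]<k$, the group $\lambda\langle\rho_A\rangle\lambda^{-1}$ contains a non-trivial element of $Q_k$. This element is a power of some $\rho_{A'}$, and comparing fixed sets gives $\lambda\partial A=\partial A'$. Since $\Lambda$ acts properly on triples of distinct points of $Z_k$, the pointwise stabiliser of $\partial A'$ is finite. Its orientation-preserving subgroup is cyclic by Lemma \ref{lem:cyclic}, so it has only one subgroup of order $k$. Thus $\lambda\langle\rho_A\rangle\lambda^{-1}=\langle\rho_{A'}\rangle$, and $N_k$ is normal in $\Lambda$.

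The group $\Lambda/N_k$ contains $\Pi$ with finite index. By Mostow rigidity, the commensuration of $\Pi$ defined by $\lambda$ is conjugation by a unique isometry $\pi(\lambda)$ of $\mb{H}^d$. Uniqueness shows that $\pi$ is a homomorphism and that it is the natural projection on $\Lambda\cap\hat Q_k$. If $\lambda\partial A=\partial A'$, then $\lambda$ conjugates a finite-index subgroup of $\Stab_{Q_k}(A)$ to one of $\Stab_{Q_k}(A')$. The images of these groups in $\Pi$ act cocompactly on $\bar A$ and $\bar A'$. Hence $\pi(\lambda)\bar A=\bar A'$, and $\pi(\lambda)\in\hat\Pi$.
\end{proof}

\subsection{The kernel}
The next argument adapts Borel's classical use of Smith theory for finite group actions on aspherical manifolds.

\begin{lem}
\label{lem:kernel}
In Lemma \ref{lem:descend}, the kernel of $\pi$ is $N_k$.
\end{lem}

\begin{proof}
Let $E=\ker\pi$. Then $E\cap Q_k=N_k$, so $[E:N_k]$ is finite.

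We first check that each $\lambda\in E$ preserves the orientation. Let $\Gamma=Q_k\cap\lambda^{-1}Q_k\lambda$, and regard the map $f_\lambda$ of Section \ref{sec:straight} as a self-map of $X_k$. The maps $p_k$ and $p_kf_\lambda$ are equivariant for the same homomorphism $\Gamma\to\Pi$. So they induce homotopic maps from the closed oriented manifold underlying $X_k/\Gamma$ to $M$. Their degrees are $[Q_k:\Gamma]$ and $\varepsilon(\lambda)[Q_k:\lambda\Gamma\lambda^{-1}]$, whence $\varepsilon(\lambda)=1$.

By Lemma \ref{lem:descend}, $E$ preserves each $N_k$-orbit of axes. So the stabiliser $E_A$ of $\partial A$ in $E$ is a finite group that surjects onto $E/N_k$. It is normalised by $\Stab_{Q_k}(A)$, hence centralised by a finite-index subgroup of it. The attracting points of this subgroup are dense in $\partial A$, so $E_A$ fixes $\partial A$ pointwise. By Lemma \ref{lem:cyclic}, all non-trivial elements of $E_A$ have fixed set $\partial A$.

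Suppose that $E\ne N_k$. Replace $E$ by a subgroup containing $N_k$ with prime index $\ell$. The stabilisers $E_A$ still surject onto $E/N_k$. We observe that in any finite subgroup $R<E$ all non-trivial elements have the same fixed set in $Z_k$. Indeed, if $R\cap N_k$ is trivial then $|R|$ divides $\ell$. Otherwise $R\cap N_k$ is a normal subgroup of $R$ with fixed set some $\partial A$, and so $R<E_A$.

The hyperbolic group $\Lambda$ has a finite-dimensional simplicial classifying space $\mc{E}$ for proper actions \cite{MS}. We may assume that the stabiliser of a simplex fixes it pointwise. Both $\mc{E}$ and $X_k$ are classifying spaces for proper actions of $N_k$, so $\mc{E}/N_k$ is homotopy equivalent to $X_k/N_k=\mb{H}^d$. By Smith's theorem \cite[Section VII.10]{Bro}, the fixed subcomplex of $E/N_k$ in $\mc{E}/N_k$ is mod $\ell$ acyclic, and in particular connected.

The cells of this subcomplex are the images of the simplices $\sigma$ with $\Stab_E(\sigma)\not\subset N_k$. Label such a cell by the $N_k$-orbit of the fixed set of $\Stab_E(\sigma)$ in $Z_k$. By the observation above, a cell has the same label as its faces, so the label is constant. But every $E_A$ fixes a vertex of $\mc{E}$, and the corresponding label is the orbit of $\partial A$. This is a contradiction, since there are infinitely many $N_k$-orbits of axes.
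\end{proof}

\finite*

\begin{proof}
Regard $\Lambda$ as a finite extension of $Q_k$. Let $\Pi_0<\Pi$ be a finite-index subgroup which is normal in $\hat\Pi$, and let $\Gamma_0$ be its preimage in $Q_k$. By Lemma \ref{lem:kernel} we have $\Gamma_0=\pi^{-1}(\Pi_0)$, so $\Lambda$ normalises $\Gamma_0$. So does $\hat Q_k$. By Lemma \ref{lem:normaliser}(2), the normaliser $\Lambda_0$ of $\Gamma_0$ in $\Homeo(Z_k)$ is a finite extension of $Q_k$. Lemma \ref{lem:kernel}, applied to $\Lambda_0$, shows that $\Lambda_0/N_k$ injects into $\hat\Pi$. Its subgroup $\hat Q_k/N_k$ already surjects onto $\hat\Pi$. Hence $\Lambda<\Lambda_0=\hat Q_k$.
\end{proof}

\section{The commensurator}
\label{sec:comm}

We now fix a large $k$ and write $Q,Y,Z,\mc{C}$ for $Q_k,Y_k,Z_k,\mc{C}_k$. Our first goal is the following statement, whose relation to \cite{LKM} was discussed in the introduction.

\begin{pro}
\label{pro:lc}
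The closure of $\mc{C}$ in $\Homeo(Z)$ is a locally compact group containing $Q$ as a cocompact lattice.
\end{pro}

In its proof $D$ denotes a double coset $Q\lambda Q\subset\mc{C}$. The letter $C$ denotes varying constants that may depend on $k$ but not on $D$. Proposition \ref{pro:theta} gives $|D/Q|=\sum_{\lambda\in D}\theta(\lambda)\le C|Q\backslash D|$. Applying this to $D^{-1}$ we get
\begin{equation}
\label{eq:cosets}
|Q\backslash D|\le C|D/Q|.
\end{equation}

\subsection{Average distortion}

\begin{lem}
\label{lem:average}
There is a map $h:\mc{C}\to Y$ with $h(\lambda q)=q^{-1}h(\lambda)$ for all $q\in Q$, such that
\[
\sum_{\lambda Q\in D/Q}d\bigl(h(a^{-1}\lambda),h(\lambda)\bigr)\le C|D/Q|\qquad\text{for all $D$ and all }a\in S.
\]
\end{lem}

\begin{proof}
Let $\Delta$ be the set of functions $\varphi:Y\to\mb{R}$ with $\varphi(y)+\varphi(y')\ge d(y,y')$ for all $y,y'$. There is a canonical retraction from $\Delta$ to the injective hull of $Y$, due to Dress, which is 1-Lipschitz for the supremum distance \cite[Proposition 3.1]{Lan}. Being canonical, it is equivariant. As $Y$ is geodesic and hyperbolic, its injective hull lies within bounded distance of $Y$ \cite[Proposition 1.3]{Lan}.

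The signed measure $\mu_\lambda=\sum_q\theta(\lambda q)\delta_{qo}$ has finite support and total mass 1. Therefore
\[
\varphi_\lambda(y)=\sup\left\{\left|\int\psi\,d\mu_\lambda-\psi(y)\right|:\psi\text{ is 1-Lipschitz}\right\}
\]
defines an element of $\Delta$. Let $h(\lambda)\in Y$ be within bounded distance of its retraction. Since $\mu_{\lambda q}=q^{-1}\mu_\lambda$, we can make this choice equivariantly. By Proposition \ref{pro:theta}(3),
\[
\mu_{a^{-1}\lambda}-\mu_\lambda=\sum_{s,q}\theta_{a,s}(\lambda q)(\delta_{qso}-\delta_{qo}).
\]
Hence $d(h(a^{-1}\lambda),h(\lambda))\le C+C\sum_{s,q}|\theta_{a,s}(\lambda q)|$. Now sum over $D/Q$, and use Proposition \ref{pro:theta}(2) and \eqref{eq:cosets}.
\end{proof}

The map $q\mapsto h(q^{-1}\lambda)$ is equivariant for the homomorphism $Q\cap\lambda Q\lambda^{-1}\to Q$ given by $q\mapsto\lambda^{-1}q\lambda$. So it is a quasi-isometry $Q\to Y$ with boundary map $\lambda^{-1}$.

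\subsection{Counting on the space of triples}
To pass to the boundary we use $\ell^p$-energies, in the spirit of Bourdon and Pajot \cite{BP}. Fix $p\ge1$ larger than the exponential growth rate of the orbit $Qo$, and for $u:Q\to\mb{R}$ put
\[
\mc{D}(u)=\sum_{q\in Q}\sum_{a\in S}|u(qa)-u(q)|^p.
\]
Let $r$ be such that $Qo$ is $(r-1)$-dense in $Y$. For a closed connected set $J\subset Z$, let $Q_r(J)$ be the set of $q\in Q$ such that $qo$ is within distance $r$ of a geodesic with both endpoints in $J$.

\begin{lem}
\label{lem:hardy}
If $u$ tends to zero at infinity along $Q_r(J)$, then $\sum_{q\in Q_r(J)}|u(q)|^p\le C\mc{D}(u)$. The constant depends on $r$ but not on $J$ or $u$.
\end{lem}

\begin{proof}
Let $b$ be an integer, to be chosen later. We assign $b$ {\em children} to each $q\in Q_r(J)$. In the visual metric $e^{-(\cdot|\cdot)_{qo}}$ on $Z$, see \cite{Bou}, the set $J$ has diameter at least $\ep=e^{-r}$. Let $\zeta$ be the endpoint of a ray from $qo$ through $o$, and choose $\xi_0\in J$ at distance at least $\ep/2$ from $\zeta$. By connectedness, for $1\le i\le b$ there is $\xi_i\in J$ at distance $i\ep/4b$ from $\xi_0$. Choose the child $q_i$ so that $q_io$ is within $r-1$ of the point at distance $R$ along the ray $[qo,\xi_i)$. If $R$ is large in terms of $b$ and $r$, the children are distinct and lie in $Q_r(J)$.

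Each $\xi_i$ is at distance at least $\ep/4$ from $\zeta$, so $(o|q_io)_{qo}$ is bounded independently of $b$ and $R$. This has two consequences. First, $d(o,q_io)\ge d(o,qo)+1$ if $R$ is large. Second, $qo$ lies near $[o,q_io]$ at distance about $R$ from $q_io$, so any element is a child of at most $b_0$ elements, where $b_0$ is independent of $b$ and $R$. Take $b=2b_0$, and then fix $R$.

Let $P$ be the operator that averages over children. Its norm on $\ell^p(Q_r(J))$ is at most $2^{-1/p}$. The elements $q^{-1}q_i$ lie in a fixed finite set, so $\|u-Pu\|_p^p\le C\mc{D}(u)$. Finally $P^ju\to0$ pointwise, so $u=\sum_{j\ge0}P^j(u-Pu)$ on $Q_r(J)$. The inequality follows.
\end{proof}

Let $\mc{T}$ be the space of triples of distinct points of $Z$. It is a connected manifold on which $Q$ acts properly and cocompactly. For a compact set $\Omega\subset\mc{T}$ put
\[
\Sigma(\Omega)=\{\lambda\in\mc{C}:\lambda\Omega\cap\Omega\ne\emptyset\}.
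\]

\begin{lem}
\label{lem:count}
There is a constant $C_\Omega$ such that $|\Sigma(\Omega)\cap D|\le C_\Omega|D/Q|$ for all $D$.
\end{lem}

\begin{proof}
Give $Z$ the round metric $\angle_o$. Choose $\ep$ such that all triples in $\Omega$ are $\ep$-separated, and cover $Z$ by closed balls of radius $\ep/10$. Let $b$ be their number. Call a ball {\em wide for $\lambda$} if its image under $\lambda$ has diameter at least $\ep/b$.

Suppose that $t$ and $\lambda t$ lie in $\Omega$, and let $J$ be any ball of the cover. The complement of the concentric ball of radius $4\ep/10$ is connected and contains two points of $t$. So these points are joined by a chain of at most $b$ balls of the cover, all disjoint from $J$, and one of them is wide for $\lambda$. Using this twice, we find two disjoint balls that are wide for $\lambda$. It therefore suffices to fix disjoint balls $J,J'$ and count the $\lambda\in D$ for which both are wide.

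Choose a Lipschitz function $\psi:Z\to[0,1]$ equal to 0 on $J$ and to 1 on $J'$. Extend it radially to $Y$, with $\psi(o)=0$. By \eqref{eq:angle} and the choice of $p$,
\begin{equation}
\label{eq:besov}
\sum_{q\in Q}|\psi(q^{-1}y)-\psi(q^{-1}y')|^p\le C\sum_{q\in Q}e^{-p\,d(qo,[y,y'])}\le C\bigl(1+d(y,y')\bigr).
\end{equation}
Again by \eqref{eq:angle}, there is an $r$ such that $q\in Q_r(\lambda J)\cap Q_r(\lambda J')$ whenever both balls are wide for $q^{-1}\lambda$. The function $u_\lambda(q)=\psi(h(q^{-1}\lambda))$ tends to 0 along $Q_r(\lambda J)$ and to 1 along $Q_r(\lambda J')$. Apply Lemma \ref{lem:hardy} to $u_\lambda$ and to $1-u_\lambda$. It shows that the coset $Q\lambda$ contributes at most $C\mc{D}(u_\lambda)$ to our count. So the total count is at most
\[
C\sum_{a\in S}\sum_{\lambda\in D}|\psi(h(a^{-1}\lambda))-\psi(h(\lambda))|^p.
\]
Group this sum by cosets $\lambda Q$. By \eqref{eq:besov} and Lemma \ref{lem:average}, it is at most $C|D/Q|$.
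\end{proof}

Fix an exhaustion $\Omega_0\subset\Omega_1\subset\cdots$ of $\mc{T}$ by compact connected sets with $Q\Omega_0=\mc{T}$.

\begin{lem}
\label{lem:tight}
There is a symmetric set $\mc{K}\subset\mc{C}$, relatively compact in $\Homeo(Z)$, such that in every $D$ at least nine tenths of the cosets $\sigma\in D/Q$ satisfy $\sigma\cap\Sigma(\Omega_0)\subset\mc{K}$.
\end{lem}

\begin{proof}
Call a left or right coset $\sigma$ of $Q$ {\em $\ep$-good} if $|\sigma\cap\Sigma(\Omega_j)|\le2^{j+1}C_{\Omega_j}/\ep$ for all $j\ge0$. By Lemma \ref{lem:count}, at most $\ep|D/Q|$ left cosets in $D$, and at most $\ep|D/Q|$ right cosets, fail to be $\ep$-good. Let $\mc{F}_\ep$ be the set of $\lambda\in\Sigma(\Omega_0)$ such that $\lambda Q$ is $\ep$-good.

For $\lambda\in\mc{F}_\ep$, the connected set $\lambda^{-1}\Omega_j$ meets $\Omega_0$ and meets a bounded number of translates $q\Omega_0$. So it lies in a compact set depending only on $j$ and $\ep$. Every $\delta$-separated pair of points of $Z$ belongs to a triple in $\Omega_j$, for some $j=j(\delta)$. It follows that $\mc{F}_\ep$ is equicontinuous, and hence totally bounded for the supremum distance.

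The elements of a right coset $Q\lambda$ are uniformly separated for this distance, because $Q$ is discrete and the distance is right-invariant. So there is an integer $b$ such that each right coset contains at most $b$ elements of $\mc{F}_{1/20}$. Put $\ep=1/(20b)$ and $\mc{K}=\mc{F}_\ep\cap\mc{F}_\ep^{-1}$. This set is relatively compact by the Arzel\`a-Ascoli theorem.

Discard the left cosets in $D$ that are not $\frac1{20}$-good. Discard also those containing an element $\lambda\in\mc{F}_{1/20}$ for which $Q\lambda$ is not $\ep$-good. At most $|D/Q|/10$ cosets are discarded. Since $Q\lambda$ is $\ep$-good exactly when $\lambda^{-1}Q$ is, the remaining cosets have the required property.
\end{proof}

\subsection{From most cosets to all cosets}
The last step is a maximum principle, related to the theorem of Moore and Schmidt on tight cocycles \cite{MoS}.

\begin{proof}[Proof of Proposition \ref{pro:lc}]
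We show that $\mc{C}=\mc{K}^4Q$. For $t\in\mc{T}$ and $x\in\mc{C}$, let
\[
U(t,x)=\{\sigma\in\mc{C}/Q:\text{every $\lambda\in\sigma$ with $t\in\lambda\Omega_0$ lies in }x\mc{K}\}.
\]
We have $yU(t,x)=U(yt,yx)$ for $y\in\mc{C}$. Every coset contains some $\lambda$ with $t\in\lambda\Omega_0$, so if $U(t,x)$ meets $U(t,x')$ then $x'\in x\mc{K}^2$. By Lemma \ref{lem:tight}, every finitely supported $Q$-invariant probability measure $\mu$ on $\mc{C}/Q$ satisfies
\begin{equation}
\label{eq:most}
\mu(U(t,1))\ge\tfrac9{10}\qquad\text{for all }t\in\Omega_0.
\end{equation}

For any finitely supported probability measure $\mu$ on $\mc{C}/Q$, put $\Psi(\mu)=\sup_{t,x}\mu(U(t,x))$. Let $\Psi_0$ be the infimum of $\Psi$. The function $\Psi$ is convex and $\mc{C}$-invariant, and the $Q$-orbits in $\mc{C}/Q$ are finite. So the infimum can be taken over $Q$-invariant measures, and $\Psi_0\ge9/10$.

Given $\lambda\in\mc{C}$, write $Q\lambda Q=\lambda_1Q\sqcup\dots\sqcup\lambda_bQ$ with $\lambda_1Q=\lambda Q$, and set $\lambda_0=1$. Let $\eta=1/(10b)$, and choose a $Q$-invariant $\mu$ with $\Psi(\mu)<\Psi_0+\eta$. Let $\mu_i=\lambda_i\mu$. By the definition of $\Psi_0$, the average of $\mu_0,\dots,\mu_b$ gives measure more than $\Psi_0-\eta$ to some $U(t,x)$. Each $\mu_i$ gives it measure less than $\Psi_0+\eta$. Hence
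\[
\mu_i(U(t,x))>\Psi_0-(2b+1)\eta>\tfrac12\qquad\text{for all }i.
\]
As $Q$ permutes the $\mu_i$, we may assume that $t\in\Omega_0$. We may also change $\lambda_1$ within its coset so that $t\in\lambda_1\Omega_0$. By \eqref{eq:most}, both $\mu_0(U(t,1))$ and $\mu_1(U(t,\lambda_1))$ are at least $9/10$. So $U(t,x)$ meets both $U(t,1)$ and $U(t,\lambda_1)$, and $\lambda_1\in\mc{K}^4$ as required.

The closure of $\mc{C}$ is thus $\overline{\mc{K}^4}Q$. It is a Polish group and a countable union of compact sets, so it is locally compact by Baire's theorem. The subgroup $Q$ is discrete and cocompact in it.
\end{proof}

\subsection{Discreteness and Theorem \ref{thmA:comm}}
We use the following result for the sphere $S^{d-1}$.

\begin{thm}[Pardon \cite{Par} in dimension 3, \cite{OAI} in general]
\label{thm:hs}
A locally compact second countable group acting continuously and faithfully on a connected topological manifold is a Lie group.
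\end{thm}

\comm*

\begin{proof}
Let $\mc{G}$ be the closure of $\mc{C}_k$. By Proposition \ref{pro:lc}, it is a non-amenable hyperbolic locally compact group.

We check that $\mc{G}$ has no non-trivial compact normal subgroup. Let $w$ belong to a compact normal subgroup, and let $q\in Q_k$ be loxodromic with attracting and repelling points $\xi^\pm$. Along a subsequence $w_j=q^{-j}wq^j$ converges to some $w'$. Choose $z$ such that $z$ and $w'z$ differ from $\xi^-$. Then $wq^jz=q^jw_jz$ converges both to $w\xi^+$ and to $\xi^+$. Attracting points are dense, so $w=1$.

By \cite[Proposition 5.10]{CCMT}, either $\mc{G}$ is totally disconnected, or it has finite index in the isometry group of a rank one symmetric space $\mb{X}$. We exclude the second case for large $k$ by the volume argument of \cite{GT}. The boundary of $\mb{X}$ is $S^{d-1}$, so $\mb{X}$ has dimension $d$, and there are finitely many possibilities for it. Normalise its maximal curvature to be $-1$. A $Q_k$-equivariant map $X_k\to\mb{X}$ which is straight on simplices has degree $\pm1$, so it is onto. Hence the covolume of $Q_k$ is at most $\pi$ times the number of $d$-simplices of $M$. Since $d\ge4$, Wang's theorem \cite{Wan} says that there are only finitely many conjugacy classes of lattices of bounded covolume in the identity component of $\Isom(\mb{X})$. The cocompact ones have torsion of bounded order, whereas $\rho_A$ has order $k$. This bounds $k$.

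So $\mc{G}$ is totally disconnected for large $k$. By Theorem \ref{thm:hs} it is a Lie group, and hence discrete. Thus $\mc{C}_k$ is a finite extension of $Q_k$, and $\mc{C}_k=\hat Q_k$ by Theorem \ref{thmA:finite}. The index is given by Lemma \ref{lem:isom}.
\end{proof}

\section{Rigidity and classification}
\label{sec:proofs}

Let $(M,B)$ and $(M',B')$ be branching pairs of dimension $d\ge4$, and mark objects attached to the second pair with a prime. Choose $k_0$ so that Theorems \ref{thmA:comm} and \ref{thmA:finite} hold for both pairs in all degrees at least $k_0$, and so that $k_0$ exceeds the orders of all finite subgroups of $\hat\Pi$ and $\hat\Pi'$.

\subsection{Matching the axes}

\begin{pro}
\label{pro:match}
Let $k,k'\ge k_0$, and let $\phi:\Gamma\to\Gamma'$ be an isomorphism between finite-index subgroups of $Q_k$ and $Q'_{k'}$. Then its boundary map induces a bijection between the axes of $X_k$ and those of $X'_{k'}$, and $k\,\nu(M,B)=k'\,\nu(M',B')$. If $k=k'$, there is a unique $\phi$-equivariant isometry $X_k\to X'_k$, and it covers an isometry of $\mb{H}^d$ taking $\mc{B}$ to $\mc{B}'$.
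\end{pro}

\begin{proof}
Identify $Z_k$ with $Z'_{k'}$ by the boundary map of $\phi$, so that $\Gamma=\Gamma'$. The groups $Q_k$ and $Q'_{k'}$ have the same commensurator, so Theorem \ref{thmA:comm} gives
\[
\hat Q_k=\hat Q'_{k'}.
\]
If $\Gamma$ is normal in both $Q_k$ and $Q'_{k'}$, this equality needs only Theorem \ref{thmA:finite}. Indeed, the normaliser of $\Gamma$ is then a finite extension of $Q_k$ containing $Q'_{k'}$, so $Q'_{k'}<\hat Q_k$. Thus $\hat Q_k$ is a finite extension of $Q'_{k'}$ and lies in $\hat Q'_{k'}$, and symmetrically. The rest of the proof does not use Theorem \ref{thmA:comm}, which justifies the statements on the Hilbert-Smith conjecture in the introduction.

Let $A'$ be an axis of $X'_{k'}$. By the choice of $k_0$, a non-trivial power of $\rho_{A'}$ maps trivially to $\hat\Pi$, and so lies in $N_k$. Hence $\partial A'=\partial A$ for an axis $A$ of $X_k$. By symmetry this is a bijection.

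Let $R_A$ be the group of orientation-preserving elements of $\hat Q_k$ that fix $\partial A$ pointwise. It is finite, and cyclic by Lemma \ref{lem:cyclic}. Its elements fix $A\cong\mb{H}^{d-2}$ pointwise, so they project to rotations about $\bar A$. Conversely, every rotation about $\bar A$ in $\hat\Pi$ has a lift preserving $A$, and this lift lies in $R_A$. The kernel of the projection is $\langle\rho_A\rangle$. Therefore the maximum of $|R_A|$ over all axes is $k\,\nu(M,B)$. Since $R_A=R_{A'}$, it is also $k'\,\nu(M',B')$.

Now suppose that $k=k'$. Then $\langle\rho_A\rangle=\langle\rho_{A'}\rangle$, as these are subgroups of the same order in a cyclic group. So $N_k=N'_k$, and we obtain an isomorphism $\hat\Pi\to\hat\Pi'$. By Mostow rigidity it is conjugation by an isometry of $\mb{H}^d$. This isometry takes $\mc{B}$ to $\mc{B}'$, because the isomorphism matches the stabilisers of their members. It therefore lifts to an isometry $\beta:X_k\to X'_k$.

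The boundary map of $\beta$ normalises $\hat Q_k=\hat Q'_k$. By Lemma \ref{lem:normaliser}(2) and Theorem \ref{thmA:finite}, the group $\hat Q_k$ is its own normaliser. After composing $\beta$ with an element of $\hat Q_k$, we may thus assume that its boundary map is that of $\phi$. Isometries are determined by their boundary maps (Lemma \ref{lem:isom}). So $\beta$ is $\phi$-equivariant, and it is the only such isometry.
\end{proof}

In particular, for GT-pairs, a homotopy equivalence between $M_k$ and $M'_{k'}$ with $k,k'\ge k_0$ identifies the stabilisers of axes, which are $\pi_1(B)$ and $\pi_1(B')$. So $B$ and $B'$ are isometric if $d\ge5$. Sisto and Viaggi \cite{SV} obtained this when all prime factors of $k$ are large.

\subsection{The remaining statements}

\mostow*

\begin{proof}
Write $V=X_k/\Gamma$ and $V'=X'_k/\Gamma'$, and let $\phi:\Gamma\to\Gamma'$ be induced by the homotopy equivalence. Both manifolds are aspherical. So the isometries in the given homotopy class are exactly those that lift to $\phi$-equivariant isometries. By Proposition \ref{pro:match}, there is exactly one.
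\end{proof}

\classify*

\begin{proof}
Part (1) is contained in Proposition \ref{pro:match}. By Lemma \ref{lem:isom}, the two pairs are commensurable if and only if some isometry of $\mb{H}^d$ takes $\mc{B}$ to $\mc{B}'$. If $k=k'$ and $V,V'$ are commensurable, Proposition \ref{pro:match} provides such an isometry. Conversely, such an isometry lifts to an identification $X_k=X'_k$. Then $\pi_1(V)$ and $\pi_1(V')$ both have finite index in $\hat Q_k$, so $V$ and $V'$ have a common finite cover.
\end{proof}

\cyclic*

\begin{proof}
By Theorem \ref{thmA:classify}(1), the manifolds $M_k$ with $k\ge k_0$ are pairwise non-commensurable. Each of the finitely many $M_j$ with $j<k_0$ is therefore commensurable with at most one of them. Enlarging $k_0$ gives (1).

The equality $\Out(\pi_1(M_k))=\Isom(M_k)$ follows from Theorem \ref{thmA:mostow}. To compute the order, let $w\in H^1(M-B;\mb{Z})$ be dual to $W$. It takes the values $\pm1$ on meridians, and $\Gamma_k=\pi_1(M_k)$ is the kernel of the induced map $Q_k\to\mb{Z}/k\mb{Z}$. An element of $\hat Q_k$ that normalises $\Gamma_k$ also normalises $\Gamma_kN_k=Q_k$. So every isometry of $M_k$ covers an isometry $\beta$ of $(M,B)$.

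Such a $\beta$ lifts to $M_k$ if and only if $\beta^*w\equiv uw$ modulo $k$ for some unit $u$, and it then has exactly $k$ lifts. Evaluation on a meridian shows that $u=\pm1$. There are finitely many classes $\beta^*w\mp w$, and they lie in a finitely generated free abelian group. So for large $k$ the lifting condition is $\beta^*w=\pm w$. We obtain (2) by taking $e$ to be the number of isometries of $(M,B)$ that satisfy it.
\end{proof}

\end{document}
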